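\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fie}{\Bbbk}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ndZ}{\mathbb{Z}}
\newcommand{\ndQ}{\mathbb{Q}}
\newcommand{\ndC}{\mathbb{C}}
\newcommand{\ndF}{\mathbb{F}}
\newcommand{\ndL}{\mathbb{L}}
\newcommand{\Sym}{\mathbb{S}}
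\newcommand{\Alt}{\mathbb{A}}
\newcommand{\ot}{\otimes}
\newcommand{\yd}[1]{\prescript{#1}{#1}{\mathcal{YD}}}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Nichols algebras over simple racks]{Exponential growth of Nichols algebras over simple racks (in arbitrary characteristic)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an arbitrary field, we prove that the Nichols algebra of a Yetter--Drinfeld module supported on a simple rack grows exponentially, unless the rack belongs to a finite list which does not depend on the field. For the proof we show that the graded characters of a Nichols algebra of subexponential growth have no zeros in the unit disc, and we study linear relations between such power series.
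\end{abstract}

\maketitle

\section{Introduction}

The lifting method \cite{AS} for pointed Hopf algebras starts with the question of how large the Nichols algebra $\NA(V)$ of a Yetter--Drinfeld module $V$ over a group is. If $V$ has several irreducible summands, one can use the Weyl groupoid \cite{HS,HV}. For irreducible $V$ the Weyl groupoid carries no information, and the problem is organized according to the support of $V$, regarded as a rack under conjugation. The basic case, singled out in \cite[page 228]{AFGV}, is that of a simple rack. Among the simple racks are the affine racks $\Aff(\ndF_q,\alpha)$, where $\alpha\ne0,1$ generates the field $\ndF_q$, the non-trivial conjugacy classes of non-abelian finite simple groups, and the classes of odd permutations in $\Sym_n$ for $n\ge5$. Finite-dimensional Nichols algebras are known over simple racks with $3$, $4$, $5$, $7$ and $10$ elements.

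In characteristic zero, Heckenberger, Meir and Vendramin \cite{HMV} classified the finite-dimensional Nichols algebras of irreducible modules over simple racks of prime size. Andruskiewitsch, Heckenberger and Vendramin \cite{AHV} extended this to solvable groups, and hence to all affine simple racks. Andruskiewitsch and Carnovale \cite{AC} treated most conjugacy classes of Chevalley groups; their paper also surveys the earlier work on simple groups and lists infinite families of classes which it leaves open. The transpositions of $\Sym_n$, $n\ge6$, were settled in \cite{AAHLRV}.

These results depend on reduction modulo a prime which is chosen to suit the rack. If the base field has positive characteristic, there is no such choice. The criteria derived from \cite{HV} remain valid, but they need a suitable decomposable subrack, which affine simple racks and many classes of simple groups do not have. Moreover, the answer does depend on the field: there is an additional example in characteristic two \cite{HLV}. We give a method which works over every field, and whose conclusion is stronger than infinite dimension.

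For finite-dimensional $V$, we say that $\NA(V)$ has \emph{exponential growth} if $\lim_k(\dim\NA^k(V))^{1/k}>1$. The limit exists by submultiplicativity.

\begin{thm}
\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $\fie$ be any field and let $V$ be a finite-dimensional Yetter--Drinfeld module over a group algebra $\fie\Gamma$. If the support of $V$ contains a simple subrack with more than $C_0$ elements, then $\NA(V)$ has exponential growth.
\end{thm}

In particular, taking all fields and all cocycles together, only finitely many simple racks support a finite-dimensional Nichols algebra. The Gelfand--Kirillov dimension in the case of prime dimension is the subject of the first question at the end of \cite{HMV}. We determine it for all but finitely many primes.

\begin{cor}
\label{cor:prime}
Let $V$ be an absolutely irreducible Yetter--Drinfeld module over a group generated by $\supp V$, over any field. If $\dim V$ is a prime larger than $C_0$, then $\NA(V)$ has exponential growth, and hence infinite Gelfand--Kirillov dimension.
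\end{cor}

In characteristic zero, finite-dimensional pointed Hopf algebras over non-abelian finite simple groups were conjectured to be group algebras, see \cite{AC}. In positive characteristic one has to allow connected Hopf algebras, such as restricted enveloping algebras. For large simple groups nothing else occurs, even under a much weaker finiteness assumption.

\begin{cor}
\label{cor:hopf}
For all but finitely many non-abelian finite simple groups $G$, the following holds over every field $\fie$. Let $H$ be a pointed Hopf algebra with group of group-likes $G$, such that no finitely generated subalgebra of $H$ has exponential growth. Then $H\cong H_1\#\fie G$ for a connected Hopf subalgebra $H_1$.
\end{cor}

We do not compute $C_0$, and our method does not determine the exceptional racks. Thus Theorem~\ref{thm:main} does not replace the results quoted above for small racks. For non-affine racks it depends on the classification of finite simple groups.

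Section~\ref{ss:preliminaries} collects facts on simple racks and on characters. In Section~\ref{ss:hochschild} we prove two general properties of the character of a Nichols algebra. Section~\ref{ss:units} is analytic and can be read independently. Affine and non-affine racks are treated in Sections~\ref{ss:affine} and~\ref{ss:nonaffine}, and the proofs are completed in Section~\ref{ss:proof}.

\subsection*{The strategy of the proof}

Suppose that $\NA(V)$ does not grow exponentially. First we show that the reciprocals of its graded characters are holomorphic and zero-free in the unit disc. The argument compares a Shapovalov determinant, a tool used for diagonal type in \cite{HY}, with the Euler characteristic of a cyclic complex, in the spirit of \cite{Igusa}.

Secondly, the twist acts by a scalar on each graded piece of the homology of $\NA(V)$. For defining relations, constraints of this kind appear in \cite{Fang,Xiong}. This gives linear relations between our zero-free functions.

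Thirdly, we adapt Cartan's Wronskian method \cite{Cartan} to power series with integral coefficients. We find that in a relation with $n$ terms, each term agrees with another one up to an error of about $n^3\log n$ in every fixed degree. For a large simple rack, the reciprocal of the Hilbert series is too far from the other terms of a well-chosen relation.

\section{Preliminaries}
\label{ss:preliminaries}

We refer to \cite{HS} for Nichols algebras and to \cite{AG} for racks. The letters $C$ and $c_0$ denote positive absolute constants, which may change from line to line. We write $\Irr(K)$ for the set of complex irreducible characters of a finite group $K$, and $\cl(K)$ for the number of its conjugacy classes.

\subsection{Simple racks}

A finite rack $X$ is \emph{simple} if it is not trivial and each surjective rack morphism from $X$ is bijective or constant. If $X$ is a subrack of a group $\Gamma$ and generates $\Gamma$, we always use the notation
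\begin{gather*}
Z=Z(\Gamma),\quad D=[\Gamma,\Gamma],\quad G=\Gamma/Z,\quad N=[G,G],\quad
m=|G/N|,\quad d=|X|.
\end{gather*}
The group $G$ is the inner group of the rack $X$. The image of $g\in\Gamma$ in $G$ is denoted by $\bar g$, and $x$ is a fixed element of $X$.

\begin{thm}[{\cite{Joyce}, \cite[\S3]{AG}}]
\label{thm:joyce}
If $X$ is simple, then $X$ is a conjugacy class of $\Gamma$ which maps injectively to $G$, and one of the following holds.
\begin{enumerate}
\item (Affine case.) $N=\ndF_d$ and $G=N\rtimes\langle\bar x\rangle$, where $\bar x$ acts as multiplication by an element of order $m>1$ which generates the field $\ndF_d$.
\item $N=S^t$ for a non-abelian simple group $S$, the $t$ factors are permuted cyclically by $\bar x$, and $C_G(N)=1$.
\end{enumerate}
\end{thm}

\subsection{Reduction to positive characteristic}

\begin{defi}
Let $\fie=\overline{\ndF}_p$ for a prime $p$, let $\Gamma$ be a finite group, and let $V\in\yd{\fie\Gamma}$ be irreducible. We call $(\Gamma,V)$ a \emph{slow pair} if
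\begin{enumerate}
\item $X=\supp V$ is a simple rack generating $\Gamma$,
\item $\NA(V)$ does not have exponential growth,
\item $D$ acts faithfully on $V$, and
\item both $x$ and $\Gamma/D$ have order $M=e|G|$, where $e$ is the exponent of the image of $\Gamma$ in $\GL(V)$.
\end{enumerate}
\end{defi}

For a slow pair we put $w=\dim V_x$. By Schur's lemma, $Z$ acts on $V$ by scalars, and $x$ acts on $V_x$ by a scalar $\lambda$. The support of $V^{\ot k}$ lies in $Dx^k$.

\begin{lem}
\label{lem:reduction}
Let $W$ be a finite-dimensional Yetter--Drinfeld module over a group, over any field, such that $\NA(W)$ does not have exponential growth. Then each simple subrack $X$ of $\supp W$ is the support of a slow pair. If $W$ itself belongs to a slow pair, then the new pair can be chosen with the same $p$ and $\lambda$.
\end{lem}

\begin{proof}
The Nichols algebra of $\bigoplus_{y\in X}W_y$ is a graded subalgebra of $\NA(W)$. So we may assume that $X=\supp W$ generates the group. As in \cite[\S3]{HMV}, we specialize an order. In a homogeneous basis, the elements of $X$ and their inverses act by matrices over a finitely generated ring. Reduce modulo a maximal ideal and extend the finite residue field to $\overline{\ndF}_p$. (This is unnecessary if the field is already $\overline{\ndF}_p$.) The ranks of the quantum symmetrizers do not increase.

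Let $V$ be an irreducible Yetter--Drinfeld submodule of the result. Its support is still $X$. The operators $y_V$, $y\in X$, are pairwise distinct by Theorem~\ref{thm:joyce}, and they generate a finite group of some exponent $e$. Let $M=e|G|$, and let $\Gamma$ be the subgroup of $\GL(V)\times\ndZ/M\ndZ$ generated by the elements $(y_V,1)$. Give $V_y$ the degree $(y_V,1)$. This does not change the braiding, and $(\Gamma,V)$ is slow.
\end{proof}

\subsection{Characters}

From now on, except in Section~\ref{ss:units}, $(\Gamma,V)$ is a slow pair and $A=\bigoplus_kA_k$ is its Nichols algebra.

We identify $\fie^\times$ with the group of complex roots of unity of order prime to $p$. The \emph{Brauer trace} $\Tr f\in\ndC$ of an operator $f$ of order prime to $p$ is the sum of its eigenvalues, taken in $\ndC$. If $f$ permutes the summands of a direct sum, then only the fixed summands contribute to $\Tr f$.

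Let $\cK$ be the Grothendieck ring of the finite-dimensional objects in $\yd{\fie\Gamma}$. It is commutative. For distinct irreducible objects $U_i$ put $|\sum n_i[U_i]|=\sum|n_i|\dim U_i$. This norm is submultiplicative. For a $p$-regular $h\in\Gamma$, for $g\in C_\Gamma(h)$ and for $\rho\in\Irr(C_\Gamma(h))$, let
\[
U(g,h)=\Tr(h|U_g),\qquad
\omega_{h,\rho}(U)=\sum_{g\in C_\Gamma(h)}U(g,h)\frac{\rho(g)}{\rho(1)}.
\]
The map $U\mapsto\sum_gU(g,h)g$ is a ring homomorphism from $\cK$ to the center of $\ndC C_\Gamma(h)$. Hence $\omega_{h,\rho}\colon\cK\to\ndC$ is a ring homomorphism. Its values are algebraic integers in the $|\Gamma|$-th cyclotomic field, and all conjugates of $\omega_{h,\rho}(U)$ have absolute value at most $\dim U$.

Define elements $E_k,P_k\in\cK$ by
\[
H=\sum_{k\ge0}[A_k]u^k,\qquad E=H^{-1}=\sum_{k\ge0}E_ku^k,\qquad
\log H=\sum_{k\ge1}P_k\frac{u^k}k.
\]
The bar complex shows that $E_k=\sum_j(-1)^j[\Tor^A_j(\fie,\fie)_k]$. We put
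\[
\cT_k=\bigoplus_j\Tor_j^A(\fie,\fie)_k,\qquad
F_{h,\rho}=\omega_{h,\rho}(E)\in\ndC[[u]],\qquad F=F_{1,1}.
\]
Thus $1/F$ is the Hilbert series of $A$. For a power series $f$ with constant term $1$ we define $p_k(f)$ by $\log f=-\sum_kp_k(f)u^k/k$. Then $p_k(F_{h,\rho})=\omega_{h,\rho}(P_k)$. If $K$ is a subgroup of $Z$ and $g\in C_\Gamma(h)$, then the orthogonality relations give
\begin{equation}
\label{eq:inversion}
\sum_{g'\in gK}E(g',h)=\frac{|K|}{|C_\Gamma(h)|}
\sum_{\rho\in\Irr(C_\Gamma(h)/K)}\rho(1)\rho(g^{-1})F_{h,\rho}.
\end{equation}

Let $d_2$ be the number of non-commuting ordered pairs in $X$. Below, $\fo$ runs over the orbits of the permutation $(y,y')\mapsto(yy'y^{-1},y)$ of $X^2$. The product $g_\fo=yy'$ is constant on $\fo$.

\begin{lem}
\label{lem:degree2}
There are integers $\pi_\fo$ with $\sum_gP_2(g,1)g=\sum_\fo\pi_\fo g_\fo$, such that:
\begin{enumerate}
\item $|\pi_\fo|\le w^2$ for the $d$ orbits $\{(y,y)\}$.
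\item $\pi_\fo\ge0$ if $\fo$ contains a commuting pair $y\ne y'$, with equality only if $c^2=\id$ on $V_y\ot V_{y'}$.
\item $\pi_\fo\ge|\fo|w^2/3$ for all other orbits.
\end{enumerate}
Moreover, all conjugates of $P_2(g,h)$ have absolute value at most $\dim(V\ot V)_g$.
\end{lem}

\begin{proof}
Let $U=\ker(\id+c)$. Then $P_2=[V\ot V]-2[U]=[A_2]-[U]$, which gives the last claim. The braiding permutes the spaces $V_y\ot V_{y'}$ with $(y,y')\in\fo$ cyclically. Hence the part $U_\fo$ of $U$ in their sum has dimension at most $w^2$, with equality only if $(-c)^{|\fo|}=\id$ there. Put $\pi_\fo=|\fo|w^2-2\dim U_\fo$, and note that $|\fo|=1$, $|\fo|=2$ and $|\fo|\ge3$ in the three cases.
\end{proof}

\section{Hochschild homology of Nichols algebras}
\label{ss:hochschild}

The \emph{twist} $\theta$ of $U\in\yd{\fie\Gamma}$ acts on $U_g$ as $g$. It commutes with all morphisms, and $\theta^{|\Gamma|}=\id$. In the formulas below, $a_i\in A$ has degree $|a_i|$ and $\Gamma$-degree $g_i$. We write $A^+=\bigoplus_{k>0}A_k$.

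Let $R$ be either $\fie[s,s^{-1}]$, or the field $\fie$ with a chosen element $s\in\fie^\times$. By a bimodule we mean a non-negatively graded $A$-bimodule $B$ in $\yd{\fie\Gamma}$ with a commuting action of $R$. Its Hochschild complex is $C_j(B)=(A^+)^{\ot j}\ot B$ with differential $\sum_{i=0}^j(-1)^i\partial_i$. For $i\ge1$, the map $\partial_i$ multiplies the $i$-th tensor factor with the next one, and
\[
\partial_0(a_1\ot\cdots\ot a_j\ot b)=s^{|a_1|}g_1\cdot(a_2\ot\cdots\ot a_j\ot ba_1).
\]
These maps are morphisms in $\yd{\fie\Gamma}$ and satisfy the simplicial identities. Let $B_{\ad}$ be the braided adjoint module \cite[\S3.7]{HS} of $B$, formed after twisting the right action by $a\mapsto(\lambda s)^{|a|}a$. It is a left $A$-module, and
\[
\ad(v)b=vb-\lambda s\,(y\cdot b)v=vb-s\,y\cdot(bv)\qquad\text{for $v\in V_y$, $y\in X$.}
\]
The following is a braided form of a standard fact on Hopf algebras.

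\begin{lem}
\label{lem:maclane}
We have $H_j(C(B))\cong\Tor_j^A(\fie,B_{\ad})$ as graded Yetter--Drinfeld modules with $R$-action.
\end{lem}

\begin{proof}
Write $[a_1,b]=a_1b-s^{|a_1|}g_1\cdot(ba_1)$. Then
\[
[a_1a_2,b]=[a_1,a_2b]+s^{|a_1|}g_1\cdot[a_2,ba_1].
\]
Since $V$ generates $A$, both sides of the claim equal $B/[V,B]$ for $j=0$. Both are homology groups of complexes which are exact functors of $B$. By the bar resolution of $B$, it suffices to show that both vanish for $j>0$ when $B=A\ot U\ot A$ is a free bimodule.

In this case, $a_0\ot b\mapsto s^{|a_0|}g_0\cdot(b\ot a_0)$ identifies the complex $(A\ot(A^+)^{\ot\bullet}\ot A)\ot U$ with $C(B)$. The first factor is the bar resolution of $A$, so the higher homology is zero. On the other hand, for $b\in U\ot A$ the element $\ad(a)(1\ot b)$ equals $a\ot b$ up to terms whose first factor has smaller degree. Hence $B_{\ad}$ is a free $A$-module.
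\end{proof}

Now let $R=\fie[s,s^{-1}]$, $B=A\ot R$ and $k\ge1$. Let $U_k^j$ be the part of degree $k$ of $(A^+)^{\ot j}$, and define an endomorphism $\tau$ of $U_k^j\ot R$ by
\[
\tau(a_1\ot\cdots\ot a_j)=(-1)^{j-1}s^{|a_1|}g_1\cdot(a_2\ot\cdots\ot a_j\ot a_1).
\]
Then $\tau^j=s^k\theta$. The map $1-\tau$ is injective, since its determinant is a polynomial in $s$ with constant term $1$. Let $N_k^j$ be its cokernel. It is finite-dimensional, and
\begin{equation}
\label{eq:stheta}
s^k\theta=\id\quad\text{on $N_k^j$.}
\end{equation}
The decomposition $A=\fie\oplus A^+$ gives $C_j(B)_k=(U_k^j\oplus U_k^{j+1})\ot R$. The second summands form a subcomplex, and the component of the differential from the first summand to the second is $(-1)^j(1-\tau)$. So $C(B)_k$ is the cone of an injective chain map. It is therefore quasi-isomorphic to its quotient complex which has $N_k^j$ in homological degree $j-1$.

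\begin{pro}
\label{pro:twist}
Each $g\in\Gamma$ acts on $(\cT_k)_g$ by the scalar $\lambda^k$.
\end{pro}

\begin{proof}
This is clear for $k=0$, so let $k\ge1$. By \eqref{eq:stheta}, the endomorphism $s^k\theta-\id$ of the bounded complex $C(B)_k$ of free $R$-modules becomes zero after composition with a quasi-isomorphism. Hence it is null-homotopic, and it remains so after the specialization $s=\lambda^{-1}$. For this value of $s$ we have $\ad(V)1=0$, so that $A_{\ad}=\fie\oplus A^+$ as $A$-modules. By Lemma~\ref{lem:maclane}, $\cT_k$ is a direct summand of the homology of the specialized complex.
\end{proof}

\begin{thm}
\label{thm:zerofree}
The series $F_{h,\rho}$ and all their Galois conjugates converge in the open unit disc and have no zeros there.
\end{thm}

\begin{proof}
Fix $k_0\ge1$ and $0<\varrho<1$. Let $r$ be a prime not dividing $p|\Gamma|$, and let $k=k_0r$. In this proof, implied constants are independent of $r$. By assumption, $\dim A_n=O(\varrho^{-n})$. For $\xi\in\fie^\times$ we denote the generalized $\xi$-eigenspace of $s$ in a space $U$ by $U[\xi]$, and for $n\ge1$ we put
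\[
\alpha_n(\xi)=\sum_j(-1)^{j-1}\big[N_n^j[\xi]\big]\in\cK.
\]

\textit{Step 1. If $r$ divides the order of $\xi$, then $|\alpha_k(\xi)|=O(r\varrho^{-k})$.}
Consider the $R$-linear map of left $A$-modules $A\ot R\to B_{\ad}$, $a\mapsto\ad(a)1$. Its matrix in degree $n$ consists of polynomials in $s$ of degree at most $n$, and is the identity for $s=0$. So the map is injective, and its cokernel $Q$ satisfies $\dim Q_n\le n\dim A_n$. In positive degrees, $\Tor^A(\fie,B_{\ad})\cong\Tor^A(\fie,Q)$. Taking Euler characteristics and using Lemma~\ref{lem:maclane}, we obtain
\[
\sum_n\big[Q_n[\xi]\big]u^n=H\sum_n\alpha_n(\xi)u^n.
\]
By \eqref{eq:stheta}, $\alpha_n(\xi)=0$ unless $\xi^{n|\Gamma|}=1$, and this forces $r\mid n$. Therefore
\[
\alpha_{lr}(\xi)=\big[Q_{lr}[\xi]\big]-\sum_{0<i<l}\alpha_{ir}(\xi)[A_{(l-i)r}],
\]
and the claim follows by induction on $l\le k_0$.

\textit{Step 2. All conjugates of $P_k(g,h)$ are $O(r^2\varrho^{-k})$.}
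The map $\tau$ sends the summand $s^iA_{k_1}\ot\cdots\ot A_{k_j}$ of $U_k^j\ot R$ isomorphically onto $s^{i+k_1}A_{k_2}\ot\cdots\ot A_{k_j}\ot A_{k_1}$. Hence $N_k^j$ has one summand $A_{k_1}\ot\cdots\ot A_{k_j}$ for each $j$-element subset
\[
\{i,\ i+k_1,\ \dots,\ i+k_1+\cdots+k_{j-1}\}\subseteq\ndZ/k\ndZ,
\]
and $s$ permutes the summands by translation. Representatives are given by $0\le i<k_1$. It follows that $\sum_j(-1)^{j-1}[N_k^j]$ is the coefficient of $u^k$ in $uH'\sum_j(1-H)^{j-1}=uH'/H$, that is, $P_k$.

The operator $\Psi=s^{-k_0|\Gamma|}$ on $N_k^j$ satisfies $\Psi^r=\id$. We claim that for $0<i<r$ the Brauer trace of $\Psi^ih$ on $\bigoplus_j(N_k^j)_g$ is a sum of $O(1)$ roots of unity, and that the same holds for the alternating sum over $j$.

Only the subsets invariant under translation by $k_0$ contribute, and there are fewer than $2^{k_0}$ of them. The corresponding summand is $U^{\ot r}$, where $\dim U\le(\dim V)^{k_0}$. On it, $s^{-k_0}$ acts by
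\[
v_1\ot\cdots\ot v_r\mapsto\pm g_1\cdot(v_2\ot\cdots\ot v_r\ot v_1),\qquad v_a\in U_{g_a}.
\]
Thus, up to sign, $\Psi^ih$ acts on $U_{g_1}\ot\cdots\ot U_{g_r}$ as the cyclic shift by $l=i|\Gamma|$ places, followed by the action of an element $\gamma\in\Gamma$ depending on $(g_a)$. If this subspace is fixed, then $g_a=\gamma g_{a+l}\gamma^{-1}$ for all $a\in\ndZ/r\ndZ$. Since $l$ is prime to $r$, the tuple is then determined by $g_1$ and $\gamma$. So at most $|\Gamma|^2$ such subspaces are fixed.

On a fixed subspace, after reordering and identifying the factors, the operator is $v_1\ot\cdots\ot v_r\mapsto v_2\ot\cdots\ot v_r\ot fv_1$ for a diagonalizable automorphism $f$ of $U_{g_1}$. Using an eigenbasis of $f$, we see that its Brauer trace is $\Tr f$. This proves the claim.

Now project onto the eigenspace of $\Psi$ for a primitive $r$-th root of unity $\eta$. We get
\[
\sum_{\xi:\ \xi^{-k_0|\Gamma|}=\eta}\alpha_k(\xi)(g,h)=\frac1rP_k(g,h)+O(1),
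\]
and likewise for all conjugates. The sum has at most $k_0|\Gamma|$ terms, and Step~1 applies to each of them.

\textit{Step 3.} Let $f$ be a Galois conjugate of $F_{h,\rho}$. The series $1/f$ converges in the unit disc. Suppose that it has zeros there, and let $z_1,\dots,z_n$ be those of least modulus $\varrho_0$, with multiplicities. Then
\[
\varrho_0^k\,p_k(f)=-\sum_a(\varrho_0/z_a)^k+o(1)\qquad(k\to\infty).
\]
Choose $\varrho>\varrho_0$, and choose $k_0$ such that each $(z_a/z_b)^{k_0}$ is either $1$ or not a root of unity. By Step~2, the sum on the right tends to zero along $k=k_0r$. By Vinogradov's theorem, the multiples of an irrational number by the primes are equidistributed modulo one. Hence the mean square of the same sum over the primes $r$ is the number of pairs $(a,b)$ with $z_a^{k_0}=z_b^{k_0}$. This number is positive, a contradiction.
\end{proof}

As a first application we bound the order of $\Gamma$.

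\begin{lem}
\label{lem:order}
If $d$ exceeds an absolute constant, then $e$ divides $2|D||G|$. In particular, $\lambda^{2|D||G|}=1$ and $|\Gamma|\le2|D|^2|G|^2$.
\end{lem}

\begin{proof}
Let $l=|D||G|$. For $g\in Dx^k$, the central elements $g^{|G|}$ and $x^{k|G|}$ are congruent modulo $D$. Hence $g^l=x^{kl}$, and this element acts on $V$ by $\lambda^{kl}$. So it suffices to prove that $\lambda^{2l}=1$.

Otherwise the order of $\lambda^l$ has a divisor $n$ which is $4$ or an odd prime. If $\cT_k\ne0$, then $\lambda^{lk^2}=\lambda^{lk}$ by Proposition~\ref{pro:twist}, and so $k\equiv0$ or $1$ modulo $n$. Choose $n$-th roots of unity $\zeta_1,\zeta_2,\zeta_3$ with mutual distances at least $1$. Then
\[
(\zeta_2-\zeta_3)F(\zeta_1u)+(\zeta_3-\zeta_1)F(\zeta_2u)+(\zeta_1-\zeta_2)F(\zeta_3u)=0.
\]
By Theorem~\ref{thm:zerofree}, the function
\[
\psi(u)=\frac{(\zeta_2-\zeta_3)F(\zeta_1u)}{(\zeta_1-\zeta_3)F(\zeta_2u)}
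\]
is holomorphic in the unit disc and omits $0$ and $1$. Since $|\psi(0)|\le2$, Landau's theorem bounds $|\psi'(0)|$ by an absolute constant. But $|\psi'(0)|\ge dw/2$.
\end{proof}

In Sections~\ref{ss:affine} and~\ref{ss:nonaffine} we may and do assume that $d$ is large enough for this lemma to apply.

\section{Linear relations between zero-free power series}
\label{ss:units}

The notation of this section is independent of the rest of the paper. Let $\ndL$ be a number field. Let $\cU$ be the group of power series with constant term $1$ and coefficients in the ring of integers of $\ndL$ which, under each embedding $\iota\colon\ndL\to\ndC$, converge and have no zeros in the open unit disc.

For $a\in\ndL$ let $\|a\|$ be the mean of $|\iota a|$ over all embeddings. Note that $\|a\|\ge1$ for non-zero algebraic integers. For $f\in\cU$ and $\delta>0$, let $|f|_\delta$ be the mean of $\big|\log|\iota f|\big|$ over all embeddings and over the circle $|u|=e^{-\delta}$. This is a non-increasing function of $\delta$. The Fourier expansion of $\log|\iota f|$ gives
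\begin{equation}
\label{eq:fourier}
\|p_k(f)\|\le2ke^{k\delta}|f|_\delta,
\end{equation}
and the same estimate holds for each embedding separately.

\begin{thm}
\label{thm:units}
Let $n\ge2$, $f_1,\dots,f_n\in\cU$ and $c_1,\dots,c_n\in\ndL$ with $\sum_ic_if_i=0$. Then $\{1,\dots,n\}$ has a partition into blocks $I$ such that
\begin{enumerate}
\item $\sum_{i\in I}c_if_i\equiv0\bmod u^2$, and
\item $\|p_k(f_i)-p_k(f_j)\|\le Cke^kn^3\log(n[\ndL:\ndQ])$ for all $i,j\in I$ and $k\ge1$.
\end{enumerate}
\end{thm}

The bound does not depend on the $c_i$. The difficulty is that a Wronskian of the $f_i$ may vanish to a very high order at $0$. For this reason we need Cartan's argument also for approximate relations.

\begin{lem}
\label{lem:wronskian}
Let $2\le m\le n$ and $f_1,\dots,f_m\in\cU$. Let $N\ge1$ and $nN<N'\le\infty$. Assume that the $f_i$ are linearly dependent modulo $u^{N'}$, and that any $m-1$ of them are linearly independent modulo $u^N$. Let $0<\delta<\delta_1\le1$ and $K\ge2$, and assume that $|f_i/f_j|_\delta\le K$ for all $i,j$. With a suitable absolute constant $C_1$, put
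\[
B=C_1n^2\log\frac{nK}{\delta_1-\delta},\qquad K_1=2+nK+3(B+nN\delta_1).
\]
\begin{enumerate}
\item If $N'=\infty$, then $|f_i/f_j|_{\delta_1}\le4(B+nN\delta_1)$.
\item If $N'<\infty$, $0<\gamma\le1$ and $N'\gamma^2>3[\ndL:\ndQ]K_1$, then
\[
|f_i/f_j|_{\delta_1+\gamma}\le4(B+1+nN\delta_1+nNK_1/N').
\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $f_1=1$. Let $\partial=u\,d/du$, and let $W_i$ be the Wronskian with respect to $\partial$ of the $f_l$ with $l\ne i$. Their span has a basis with distinct vanishing orders less than $N$. The order of $W_i$ is the sum of these, so it is less than $nN$. All coefficients of the relation modulo $u^{N'}$ are non-zero. Hence the $W_i$ are non-zero scalar multiples of each other modulo $u^{N'}$. So they have a common order $\nu<nN$. Their leading coefficients $w_i$ are non-zero algebraic integers, and $W_i/w_i\equiv W_1/w_1\bmod u^{N'}$. Put
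\[
\Delta_i=\frac{W_i}{\prod_{l\ne i}f_l}=\det\Big(\frac{\partial^af_l}{f_l}\Big)_{\substack{0\le a\le m-2\\ l\ne i}},\qquad
\Theta=\frac{\Delta_1}{w_1},\qquad R_i=w_if_i\Theta-\Delta_i.
\]
Then $\Theta=u^\nu+\cdots$ and $R_i\equiv0\bmod u^{N'}$.

\textit{Step 1. An upper bound for $\Delta_i$.}
Fix an embedding $\iota$ and omit it from the notation for functions. Let $\eta=\delta_1-\delta$ and $\varrho=e^{-\delta_1}$. Let $K_\iota$ be the mean of $1+\sum_l\big|\log|f_l|\big|$ over $|u|=e^{-\delta}$. By \eqref{eq:fourier}, $|\partial\log f_l|\le8K_\iota/\eta^2$ for $|u|\le e^{-\delta-\eta/2}$. With $\epsilon=\eta^2/(8K_\iota)$, it follows that $|f_l(ue^v)/f_l(u)|\le e$ for $|u|\le\varrho$ and $|v|\le\epsilon$. By Cauchy's estimate, $|\partial^af_l/f_l|\le e\,a!\,\epsilon^{-a}$ for $|u|\le\varrho$. Therefore
\[
\log|\Delta_i|\le B_\iota:=Cn^2\log(nK_\iota/\eta)\qquad\text{for $|u|\le\varrho$.}
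\]
By concavity of the logarithm, the mean of the $B_\iota$ is at most $B$. Cauchy's estimate also gives $\log|w_i|\le B_\iota+\nu\delta_1$.

\textit{Step 2. Let $\psi_i=\log|w_if_i|$ and $\psi=\max_i\psi_i$. If the mean of $\psi$ over all embeddings and over $|u|=e^{-\delta'}$ is at most $B'$, then $|f_i/f_j|_{\delta'}\le4B'$.}
Indeed, the mean of $\psi_i$ is non-negative, since $w_i$ is a non-zero algebraic integer. So the mean of $|\psi_i-\psi_j|=2\max(\psi_i,\psi_j)-\psi_i-\psi_j$ is at most $2B'$. For each embedding, $\log|f_i/f_j|$ is obtained from $\psi_i-\psi_j$ by subtracting its mean over the circle.

If $N'=\infty$, then $R_i=0$ and $\psi+\log|\Theta|\le B_\iota$ on $|u|=\varrho$. By Jensen's formula, the mean of $\log|\Theta|$ on this circle is at least $-\nu\delta_1$. This proves (1).

\textit{Step 3. Proof of (2).}
For each embedding, let $h$ be the harmonic function on $|u|<\varrho$ with boundary values $1+\log^+\max_i|R_i|$. Since $R_i=(w_i/w_1)f_i\Delta_1-\Delta_i$, these values are at most
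\[
2+\sum_l\big|\log|f_l|\big|+B_\iota+\log^+\max_i|w_i|+\log^+|1/w_1|.
\]
The mean of $\log^+|1/w_1|$ over the embeddings is at most that of $\log^+|w_1|$. Hence the mean of $h(0)$ is at most $K_1$, and $h(0)\le[\ndL:\ndQ]K_1$ for each embedding.

Let $g(u)=\log(\varrho/|u|)$. The maximum principle for $R_i/u^{N'}$ gives $\log|R_i|\le h-N'g$. Let $\Omega$ be the open set where $N'g>h$. It contains $0$, and its closure lies in $|u|<\varrho$ because $h\ge1$. On the boundary of $\Omega$ we have $N'g=h$, so that $|R_i|\le1$ and $\psi+\log|\Theta|\le B_\iota+1$. The function
\[
\psi+\log|\Theta|+\nu(g-h/N')=\psi+\log|\Theta/u^\nu|-\nu\delta_1-\nu h/N'
\]
is subharmonic. Hence it is at most $B_\iota+1$ throughout $\Omega$.

By Harnack's inequality, $h\le3h(0)/\gamma<N'\gamma$ on the circle $g=\gamma$. So this circle lies in $\Omega$. Averaging over it and using Jensen's formula, we see that the mean of $\psi$ on it is at most $B_\iota+1+\nu\delta_1+\nu h(0)/N'$. Now average over the embeddings and apply Step~2.
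\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:units}]
We use a standard fact on matroids. A \emph{circuit} in a finite family of non-zero vectors is a minimal dependent subfamily. The family splits into \emph{components}, such that any two members of a component lie in a common circuit, and the span of the family is the direct sum of the spans of the components. In particular, each linear relation splits into relations within the components.

For an integer $K\ge2$, call a set $I\subseteq\{1,\dots,n\}$ \emph{$K$-good} if
\[
\sum_{i\in I}c_if_i\equiv0\bmod u^{K^{8n}}\quad\text{and}\quad
|f_i/f_j|_{K^{-8n}}\le K\quad\text{for all $i,j\in I$.}
\]

\textit{Step 1. The components of $(f_i)$ are $K$-good for all large $K$.}
Fix a circuit, and let $T(\delta)=2+\max|f_i/f_j|_\delta$, where $i,j$ run over the circuit. By Lemma~\ref{lem:wronskian}(1) there is a constant $a$, depending on the circuit, such that
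\[
T(\delta'')\le a\log\frac{T(\delta')}{\delta''-\delta'}\qquad\text{for all $0<\delta'<\delta''\le1$.}
\]
Suppose that $T(\delta)>\delta^{-1/(8n)}$, and put $\delta_j=(1+2^{-j})\delta/2$. Then $T(\delta_{j+1})\ge2^{-j-2}\delta\exp(T(\delta_j)/a)$. If $\delta$ is small enough, induction gives $T(\delta_j)\ge2^j\delta^{-1/(8n)}$ for all $j\ge0$. This contradicts $T(\delta_j)\le T(\delta/2)$.

\textit{Step 2. Let $K_0=(C_2n[\ndL:\ndQ])^{16}$, where $C_2$ is a large absolute integer, and let $K\ge K_0$. Then each $K$-good set $I$ has a partition into sets $J$ such that}
\begin{equation}
\label{eq:descent}
\sum_{i\in J}c_if_i\equiv0\bmod u^{K^{6n}},\qquad
|f_i/f_j|_{K^{-2n}}\le Cn^3\log K\quad(i,j\in J).
\end{equation}
Consider the ranks of $(f_i)_{i\in I}$ modulo $u^{K^{6n+2l}}$ for $0\le l\le n$. They are non-decreasing and lie between $1$ and $n$. Hence there is $N$ with $K^{6n}\le N\le K^{8n-2}$ such that the ranks modulo $u^N$ and $u^{N'}$ agree, where $N'=K^2N$. Then each relation modulo $u^N$ holds modulo $u^{N'}$.

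Let the sets $J$ be the components modulo $u^N$. This gives the congruence in \eqref{eq:descent}. Apply Lemma~\ref{lem:wronskian}(2) to the circuits modulo $u^N$, with $\delta=K^{-8n}$, $\delta_1=2\delta$ and $\gamma=K^{-3n}$. Here $B\le Cn^3\log K$, $nN\delta_1\le1$ and $K_1\le2nK$. Thus
\[
N'\gamma^2\ge K^2>3[\ndL:\ndQ]K_1,\qquad nNK_1/N'\le1,\qquad\delta_1+\gamma\le K^{-2n},
\]
and \eqref{eq:descent} follows.

\textit{Step 3.} For $K\ge K_0$, the bound in \eqref{eq:descent} is at most $K^{1/4}$. So, if $K$ is a fourth power, the sets $J$ are $K^{1/4}$-good. Start with Step~1 for $K=K_0^{4^l}$ with $l$ large, and apply Step~2 $l$ times. We arrive at a partition into $K_0$-good sets. One more application gives \eqref{eq:descent} with $K=K_0$. The theorem follows from \eqref{eq:fourier}.
\end{proof}

By Theorem~\ref{thm:zerofree}, the series $F_{h,\rho}(\zeta u)$, where $\zeta$ is a root of unity, belong to $\cU$ for any number field containing their coefficients. Unless stated otherwise, we apply Theorem~\ref{thm:units} with the cyclotomic field of level $4|\Gamma|^2$.

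\section{Affine racks}
\label{ss:affine}

\begin{pro}
\label{pro:affine}
For slow pairs with affine support, $d$ is bounded by an absolute constant.
\end{pro}

\begin{proof}
Let $p_0$ be the characteristic of $\ndF_d$, and let $K=Z\cap D$. Since $\Gamma/D$ is cyclic, $[D,\Gamma]=D$. So $x-1$ is surjective, and hence injective, on $D/[D,D]$. It follows that $K=[D,D]$. This central subgroup has exponent dividing $p_0$, and it is cyclic since it acts faithfully by scalars. Thus $D$ is a $p_0$-group of order at most $d^2$, and $|\Gamma|\le2d^8$ by Lemma~\ref{lem:order}.

\textit{Case 1. Some prime $r\ne p$ divides $m$.}
Let $y$ be the $r$-part of $x$, and let $\mu$ be the $r$-part of $\lambda$. The group $C_\Gamma(y)=\langle x\rangle Z$ has $d$ conjugates and meets $X$ only in $x$.

Let $k$ be prime to $r$. Each element of $Dx^k$ has exactly one fixed point on $X$, so it lies in exactly one conjugate of $C_\Gamma(y)$. The elements $g$ of $Dx^k\cap C_\Gamma(y)=Kx^k$ have $r$-part $y^k$. By Proposition~\ref{pro:twist}, $y^k$ acts on $(\cT_k)_g$ by $\mu^k$, and hence $y$ acts by $\mu$. So the coefficient of $u^k$ in $F-d\mu^{-1}F_{y,1}$ vanishes. For a primitive $r$-th root of unity $\zeta$ we obtain
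\[
F(u)-F(\zeta u)-d\mu^{-1}F_{y,1}(u)+d\mu^{-1}F_{y,1}(\zeta u)=0.
\]
The values of $p_1$ on the four series are $dw$, $\zeta dw$, $\mu w$ and $\zeta\mu w$. In Theorem~\ref{thm:units}, the block of $F(u)$ has another member. Hence $(d-1)w\le C\log d$, and $d$ is bounded.

\textit{Case 2. The number $m$ is a power of $p$.}
Then $p_0\ne p$, so an element $h\in D\setminus Z$ is $p$-regular. If $(\cT_k)_g\ne0$ for some $g\in hK$, then $M\mid k$. In this case $\lambda^k=1$, and $K$ acts trivially on $\cT_k$. So $h$ acts trivially on $(\cT_k)_g$ by Proposition~\ref{pro:twist}. By \eqref{eq:inversion},
\begin{equation}
\label{eq:hrelation}
\frac1{|\Gamma|}\sum_{\chi\in\Irr(\Gamma/K)}\chi(1)\chi(h^{-1})F_{1,\chi}
=\frac1{|C_\Gamma(h)|}\sum_{\rho\in\Irr(C_\Gamma(h)/K)}\rho(1)\rho(h^{-1})F_{h,\rho}.
\end{equation}
The linear characters $\chi$ have positive coefficients. Evaluation at $u=0$ shows that the block of $F$ contains a series $f$ which is either $F_{1,\chi}$ with $\chi(1)>1$, or $F_{h,\rho}$. Non-linear irreducible characters of $\Gamma/K$ are induced from $DZ/K$, and $C_\Gamma(h)\le DZ$. Hence $f$ is a series in $u^m$. Theorem~\ref{thm:units} gives
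\begin{equation}
\label{eq:d25}
\|p_k(F)-p_k(f)\|\le Cke^kd^{25}\qquad\text{for all $k\ge1$.}
\end{equation}

The twist permutes the summands of $V^{\ot k}$, which are indexed by $X^k$, by conjugating each tuple with its product. Let $\epsilon_kd^k$ be the number of orbits. Then $V^{\ot k}$ is generated over $\fie[\theta]$ by $\epsilon_k(dw)^k$ elements. By the bar complex, $\cT_k$ is a subquotient of a sum of at most $2^k$ copies of $V^{\ot k}$. Over a principal ideal domain, a subquotient needs no more generators than the module. Since $\theta$ is a scalar on $\cT_k$, we get
\[
\dim\cT_k\le2^k\epsilon_k(dw)^k.
\]
Thus the coefficients of $z^k$ in $\tilde F(z)=F(z/dw)$, and in all conjugates of $\tilde f(z)=f(z/dw)$, have absolute value at most $2^k\epsilon_k$.

If $m\nmid k$, then each non-constant tuple has an orbit of length at least $m/k$. If $m\mid k$, then all but $d^{k-1}$ tuples have a product acting on $X$ as a non-zero translation. Therefore
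\[
\epsilon_k\le k/m+1/d\quad(k\ge2,\ m\nmid k),\qquad
\epsilon_k\le1/p_0+1/d\quad(k\ge1,\ m\mid k).
\]

Suppose that there is a sequence of such slow pairs with $d\to\infty$. Limits of series are taken coefficientwise. Passing to a subsequence, we may assume that $\tilde F$ tends to a series $\Phi=1-z+\cdots$, and that $m$ is constant or tends to infinity. If $m$ is constant, then $p_0\to\infty$, since $d\le p_0^m$. In both cases $\tilde f\to1$, uniformly in the embedding. By \eqref{eq:d25}, $\log\Phi$ is a polynomial.

If $m\to\infty$, then $\Phi=1-z$, a contradiction. If $m$ is constant, then $\sum_{\zeta^m=1}\Phi(\zeta z)=m$. But the exponentials of distinct polynomials without constant term are linearly independent. So this is impossible, too.
\end{proof}

\section{Non-affine racks}
\label{ss:nonaffine}

In this section $N=S^t$, as in Theorem~\ref{thm:joyce}(2). We write $a\preccurlyeq b$ if $a\le C(\log|G|)^Cb$ for an absolute constant $C$. We use the following facts on non-abelian finite simple groups $S$.
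\begin{enumerate}
\item[(G1)] The Schur multiplier and $\Out S$ have order at most $C\log|S|$. This is read off from the list of finite simple groups.
\item[(G2)] Each element of $S$ is a product of at most $C\log|S|$ members of any given non-trivial conjugacy class \cite[Theorem 1.1]{LS}.
\item[(G3)] For each prime $p$, the proportion of $p$-regular elements in $S$ is at least $c_0/\log|S|$ \cite{BPS}.
\end{enumerate}

\subsection{A bound in terms of class numbers}

\begin{lem}
\label{lem:gap}
We have $m\preccurlyeq1$ and $|Z\cap D|\preccurlyeq1$. Moreover, with $\gamma=c_0/(\log|G|)^2$,
\begin{enumerate}
\item $|\chi(g)|\le(1-\gamma)\chi(1)$ for all $g\in\Gamma\setminus Z$ and all non-linear $\chi\in\Irr(\Gamma)$, and
\item $d_2\ge\gamma d(d-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly $m\le t|\Out S|$. The group $\Gamma/[D,D]$ is cyclic modulo its center, so $D$ is perfect. Thus $D$ is a central product of $t$ quasisimple groups. Their centers lie in $Z$ and are permuted transitively by $x$, so they all equal $Z\cap D$. Now (G1) gives the first claim.

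(1) Realize $\chi$ by unitary matrices. Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm, normalized by $\|1\|_2=1$, and let $\epsilon=1-|\chi(g)|/\chi(1)$. Then $\|g-\zeta\|_2=\sqrt{2\epsilon}$ for a scalar $\zeta$ of modulus $1$. Since $C_G(N)=1$, there are $a,b\in D$ such that $g'=[[g,a],b]$ maps to a non-trivial element of one factor $S$. We have $\|g'-1\|_2\le4\sqrt{2\epsilon}$. By (G2), each $y\in D$ is a product of a central element and at most $C\log|G|$ conjugates of $g'$. Hence
\[
|\chi(y)|/\chi(1)\ge1-C\epsilon(\log|G|)^2\qquad\text{for all $y\in D$.}
\]
All constituents of $\chi|_D$ have degree at least $2$. So the mean of $|\chi|^2/\chi(1)^2$ over $D$ is at most $1/4$, and (1) follows.

(2) The group $D$ is transitive on $X$. Thus the permutation character of $X$ has only one linear constituent, and its value at $x$ is at most $1+(1-\gamma)(d-1)$.
\end{proof}

\begin{pro}
\label{pro:classnumber}
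We have $d\preccurlyeq\cl(S)^{3t/2}$.
\end{pro}

\begin{proof}
Let $\kappa=\cl(S)^t$.

\textit{Step 1. The choice of $h$.}
By (G3) there is a $p$-regular $h_1\in S\setminus\{1\}$ with $|C_S(h_1)|\preccurlyeq\cl(S)$. Let $h\in D$ be a $p$-regular lift of $(h_1,\dots,h_1)$ if $t\le2$, and of $(h_1,1,\dots,1)$ if $t\ge3$. In both cases $\cl(C_N(\bar h))\preccurlyeq\kappa$. Let $d_h$ be the number of pairs in $X^2$ whose product centralizes $h$. If $t\le2$, then $d_h\le d|C_G(\bar h)|\preccurlyeq d\kappa$. If $t\ge3$, then $d_h=0$, since a product of two elements of $X$ moves the first factor of $N$.

Choose $z\in Z\cap Dx^m$. Since $e$ divides $M/m$, the element $z^{M/m}\in D$ acts trivially on $V$. Hence $\langle z\rangle\cap D=1$, and $D$ embeds in $\Gamma/\langle z\rangle$ with index $m$. Passing to a subgroup of index $i$, or to a quotient by a normal subgroup of order $i$, changes the class number by a factor of at most $i$. The image of $C_D(h)$ has index at most $|Z\cap D|$ in $C_N(\bar h)$. So Lemma~\ref{lem:gap} gives
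\[
\cl(\Gamma/\langle z\rangle)\preccurlyeq\kappa,\qquad
\cl(C_\Gamma(h)/\langle z\rangle)\preccurlyeq\kappa.
\]

\textit{Step 2. There is a linear relation with $n\preccurlyeq\kappa$ terms, in which $F(u)$ has a non-zero coefficient, and whose terms are of the following types:}
\begin{enumerate}
\item[(a)] $F(\zeta u)$, for pairwise distinct roots of unity $\zeta$;
\item[(b)] $F_{1,\chi}(\zeta u)$, with $\chi$ non-linear and $\zeta$ a root of unity;
\item[(c)] $F_{h,\rho}(u)$.
\end{enumerate}
Let $z$ act on $V$ by $\mu$, and put $\varphi_j=\lambda^{mj}\mu^{-mj^2}$. Let $g\in D$. The coset $g\langle z\rangle$ meets $Dx^k$ only if $k=mj$ for some $j$, and then only in $gz^j$. By Proposition~\ref{pro:twist}, $g$ acts on $(\cT_{mj})_{gz^j}$ by $\varphi_j$. If $\varphi_j=1$ for all $j$, then \eqref{eq:hrelation} holds with $K=\langle z\rangle$. This relation is as required, since $F_{1,\chi}(u)=F(\chi(x)u)$ for linear $\chi$.

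Otherwise choose a prime $r$ such that the $r$-part of $\varphi_j$ is not always $1$. Write this $r$-part as $\epsilon^{j(a-bj)}$, where $\epsilon$ has order $r^i>1$ and $a,b$ are not both divisible by $r$. Let $r'=r$ if $r$ is odd, and $r'=4$ if $r=2$. There is an integer $j_0$ such that $\varphi_j=1$ implies $j\equiv0$ or $j_0$ modulo $r'$. This is clear for odd $r$. If $r=2$ and $a+b$ is odd, then $j$ has to be even. If $r=2$ and $a,b$ are odd, then $i\ge2$, and we can take $j_0=ab$.

Taking $g=1$, we see from \eqref{eq:inversion} that
\[
Y=\sum_{\chi\in\Irr(\Gamma/\langle z\rangle)}\chi(1)^2F_{1,\chi}
\]
involves only powers $u^{mj}$ with $j\equiv0$ or $j_0$ modulo $r'$. Let $\xi$ be a primitive $mr'$-th root of unity and let $\eta=\xi^{mj_0}$. Then
\[
Y(\xi^2u)-(1+\eta)Y(\xi u)+\eta Y(u)=0.
\]
For linear $\chi$ we have $\chi(x)^m=1$. Since $r'\ge3$, the numbers $\chi(x)\xi^l$ with $0\le l\le2$ are pairwise distinct. So this relation is as required.

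\textit{Step 3.} Apply Theorem~\ref{thm:units}. The series $F(u)$ and $F(-u)$ are independent modulo $u^2$, so the block of $F(u)$ contains a term $f$ other than these two. By Lemmas~\ref{lem:order} and~\ref{lem:gap}, $\log|\Gamma|\preccurlyeq1$. Hence
\[
\|p_2(F)-p_2(f)\|\preccurlyeq\kappa^3.
\]
We bound the left side from below by Lemma~\ref{lem:degree2}. First note that $p_2(F)=\sum_\fo\pi_\fo\ge w^2(d_2/3-d)$. For type (a), the difference is $(1-\zeta^2)p_2(F)$, and $\|1-\zeta^2\|\ge1$. For type (b), the difference is
\[
\sum_\fo\pi_\fo\Big(1-\zeta^2\frac{\chi(g_\fo)}{\chi(1)}\Big).
\]
A product of two non-commuting elements is not central. So, by Lemma~\ref{lem:gap}(1), the real part of each conjugate of this sum is at least $w^2(\gamma d_2/3-2d)$. For type (c), $\|p_2(f)\|\le w^2d_h$. In all cases we conclude that
\[
\gamma d_2/3-2d-d_h\preccurlyeq\kappa^3.
\]
By Lemma~\ref{lem:gap}(2), $d^2\preccurlyeq d\kappa+\kappa^3$. This proves the proposition.
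\end{proof}

\subsection{Small classes of permutations}

Proposition~\ref{pro:classnumber} says nothing about permutations with small support. For these we use a much shorter relation. It comes from a block of defect one, as studied by Brauer \cite{Brauer}.

If a permutation in $\Sym_n$ moves exactly $b$ points, then the number of its conjugates under $\Alt_n$ is at least
\begin{equation}
\label{eq:classsize}
\frac12\binom nb\lfloor b/2\rfloor!.
\end{equation}
To see this, choose first the support, then the cycle through its least point, and continue by induction.

\begin{pro}
\label{pro:permutations}
Let $r\equiv3\bmod4$ be a prime exceeding a suitable absolute constant. Then there is no slow pair with $p\ne r$ such that $G$ is $\Alt_r$ or $\Sym_r$ and $\bar x$ has a fixed point.
\end{pro}

\begin{proof}
Suppose that $(\Gamma,V)$ is such a pair.

\textit{Step 1. A relation with at most $2r$ terms.}
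The conjugates of $\bar x$ under the stabilizer $\Alt_{r-1}$ of a fixed point form a simple subrack. Apply Lemmas~\ref{lem:reduction} and~\ref{lem:order} to it. Since the Schur multiplier of a large alternating group has order $2$, we find that the order of $\lambda$ is prime to $r$. The order of $\bar x$ is prime to $r$ as well, and hence so is the order of $x$ on $V$. Thus $r^2$ does not divide the order of the image of $\Gamma=D\langle x\rangle$ in $\GL(V)$.

Let $\sigma\in D$ have order $r$. It is not central in this image, so $Z$ acts by scalars of order prime to $r$. We have $C_\Gamma(\sigma)=\langle\sigma\rangle\times Z$. By Proposition~\ref{pro:twist}, $\sigma$ acts trivially on $(\cT_k)_g$ for all $k$ and all $g\in C_\Gamma(\sigma)\setminus Z$. Since $G$ has $(r-2)!$ Sylow $r$-subgroups,
\[
\sum_{g:\ \bar g\text{ is an $r$-cycle}}E(g,1)=(r-2)!\sum_{g\in C_\Gamma(\sigma)\setminus Z}E(g,\sigma).
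\]
For $\chi\in\Irr(G)$ let $\epsilon_\chi$ be the mean of $\chi$ over the $r$-cycles. By \eqref{eq:inversion},
\begin{equation}
\label{eq:hooks}
\sum_{\chi\in\Irr(G)}\chi(1)\epsilon_\chi F_{1,\chi}
=\frac{|G|}{r(r-1)}\sum_{\psi\in\Irr(C_\Gamma(\sigma)/Z)}(F_{\sigma,1}-F_{\sigma,\psi}).
\end{equation}
Let $\mathcal H$ be the set of $\chi$ with $\epsilon_\chi\ne0$. By the Murnaghan--Nakayama rule, it consists of the constituents of the exterior powers $\Lambda^i$, $0\le i<r$, of the standard representation of dimension $r-1$. For $\Sym_r$ these are $r$ characters with $\epsilon_\chi=\pm1$. For $\Alt_r$ they are $(r-1)/2$ characters with $\epsilon_\chi=\pm1$ and two with $\epsilon_\chi=\pm1/2$. All series occurring in \eqref{eq:hooks} have coefficients in the $r$-th cyclotomic field. We apply Theorem~\ref{thm:units} with this field.

\textit{Step 2. All $F_{1,\chi}$ with $\chi\in\mathcal H$ lie in the block of $F$.}
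Let $I\subseteq\mathcal H$ be the set of those which do. Evaluating at $u=0$, we see that $\sum_{\chi\in I}\chi(1)\epsilon_\chi$ is a multiple of $|G|/(r(r-1))$. Its absolute value is at most $2^{r-1}$, so it is zero. Summing $\chi$ over $\langle\bar\sigma\rangle$ gives $\chi(1)+(r-1)\epsilon_\chi\in r\ndZ$. Hence $r$ divides $\sum_{\chi\in I}4\epsilon_\chi^2$. For $\Sym_r$ this forces $I=\mathcal H$. For $\Alt_r$ the sum is $4a+b$ with $1\le a\le(r-1)/2$ and $0\le b\le2$. It cannot be $r$, since $r\equiv3\bmod4$. So it is $2r$, and again $I=\mathcal H$.

\textit{Step 3.} For rational $v\in[0,1]$ and $g\in G$ let
\[
\phi_v(g)=\sum_{i=0}^{r-1}v^i(1-v)^{r-1-i}\operatorname{tr}(g|\Lambda^i)
=\prod_l\big((1-v)^l-(-v)^l\big),
\]
where $l$ runs over the lengths of the cycles of $g$. This is a convex combination of the functions $\chi/\chi(1)$ with $\chi\in\mathcal H$, and $\phi_0=1$. Put $\Phi_k(v)=\sum_gP_k(g,1)\phi_v(\bar g)\in\ndQ$. By Step~2,
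\begin{equation}
\label{eq:Phi}
|\Phi_k(v)-\Phi_k(0)|\le Cr^3\log r\qquad\text{for $k=2,3$.}
\end{equation}
For $g\ne1$ we have $0\le\phi_{1/2}(g)\le1/4$. So, by Lemma~\ref{lem:degree2},
\begin{equation}
\label{eq:Phi2}
\Phi_2(0)-\Phi_2(1/2)=\sum_\fo\pi_\fo\big(1-\phi_{1/2}(\bar g_\fo)\big)\ge w^2(d_2/4-d).
\end{equation}
If $\bar x$ is not a transposition, then $d\ge c_0r^3$ by \eqref{eq:classsize}. By Lemma~\ref{lem:gap}(2), the right side is then at least $c_0r^4/(\log r)^2$. This contradicts \eqref{eq:Phi}.

\textit{Step 4. Transpositions.}
Now all terms of the sum in \eqref{eq:Phi2} are non-negative, since $\bar x^2=1$. The $3\binom r4$ orbits of pairs of distinct commuting elements are conjugate to each other. By \eqref{eq:Phi}, they have $\pi_\fo=0$. Thus $c^2=\id$ on $V_x\ot V_y$ whenever $y\in X\setminus\{x\}$ commutes with $x$, and so $y$ acts on $V_x$ by a scalar. These elements $y$, together with $x$ and $Z$, generate $C_\Gamma(x)$. Since $V$ is irreducible, $w=1$.

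For a cycle type $\beta$, let $a_\beta\in\ndZ$ be the sum of $P_3(g,1)$ over the preimages $g$ of one permutation of type $\beta$, and let $n_\beta$ be the number of permutations of this type. We have
\[
P_3=3[A_3]-3[A_2][V]+[V]^3.
\]
Permutations of types $(4)$, $(3,2)$ and $(2,2,2)$ have $16$, $9$ and $6$ factorizations into three transpositions. So the corresponding $a_\beta$ are bounded independently of $r$, and $a_{(4)}\equiv16\not\equiv0\bmod3$.

The only other products of three transpositions are transpositions. Hence $\Phi_3$ is a polynomial of degree at most three in $1-2v$, with cubic coefficient
\[
\tfrac12a_{(4)}n_{(4)}+\tfrac34a_{(3,2)}n_{(3,2)}+a_{(2,2,2)}n_{(2,2,2)}.
\]
By \eqref{eq:Phi}, this has absolute value at most $Cr^3\log r$. But the three class sizes have orders of magnitude $r^4$, $r^5$ and $r^6$. For large $r$ it follows in turn that $a_{(2,2,2)}$, $a_{(3,2)}$ and $a_{(4)}$ vanish, a contradiction.
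\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{ss:proof}

We need two more known facts. If $S$ is of Lie type, let $\ell$ be the rank of the ambient simple algebraic group, and let $q$ be the absolute value of the eigenvalues of the Steinberg endomorphism on the character lattice.
\begin{enumerate}
\item[(G4)] For all non-abelian simple $S$, $\cl(S)\le|S|^{1/2}$ \cite{GR}. For $S$ of Lie type, $\cl(S)\le Cq^\ell$ \cite[Corollary 1.2]{FG}. Moreover, $\cl(\Alt_n)\le2\exp(3\sqrt n)$ by the usual bound for the partition function.
\item[(G5)] Let $S$ be of Lie type and let $y\in\Aut S$ have prime order. Then $q^{5\ell/3}\le C(\log|S|)^C[S:C_S(y)]$, unless $S=\PSL_2(q)$ and $y$ is a field automorphism of order $2$.
\end{enumerate}
We explain how to read off (G5) from the literature. In an exceptional group, each proper subgroup has index at least $c_0q^{2\ell}$ \cite[Table 4]{GMPS}. For a classical group with natural module of dimension $n$, the class sizes are given in \cite[\S3]{Burness}; see in particular Corollary 3.38 and Lemma 3.48 there. Up to conjugation in $\Aut S$, and up to a factor $C(\log|S|)^C$, the lower bounds are as follows.
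\begin{itemize}
\item If $y$ is induced by a linear map: $q^{2n-2}$ in the linear and unitary cases, $q^n$ in the symplectic case, and $q^{n-1}$ in the orthogonal case with $n\ge7$.
\item If $y$ is a field or graph-field automorphism of order $j$: $|S|^{1-1/j}$.
\item If $y$ is a graph automorphism of a linear or unitary group: $q^5$ for $n=3$, and $q^{(n^2-n-2)/2}$ for $n\ge4$.
\item If $y$ is a triality automorphism: $q^{14}$.
\end{itemize}

By Lemma~\ref{lem:reduction}, it suffices to show that there is no sequence of slow pairs with $d\to\infty$. Suppose that there is one. We pass to subsequences without further notice. By Proposition~\ref{pro:affine} we may assume that $N=S^t$, and then $d\preccurlyeq\cl(S)^{3t/2}$ by Proposition~\ref{pro:classnumber}. Let $\vartheta$ be the automorphism of the first factor of $N$ induced by $\bar x^t$. Projection to this factor identifies $C_N(\bar x)$ with $C_S(\vartheta)$. Hence
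\begin{equation}
\label{eq:final}
d=|S|^{t-1}[S:C_S(\vartheta)]\preccurlyeq\cl(S)^{3t/2}.
\end{equation}

If $t\ge5$, then (G4) gives $|N|^{1/20}\preccurlyeq1$. This is impossible, since $|G|=m|N|\to\infty$ and $m\preccurlyeq1$. So $t\le4$ and $|S|\to\infty$, and $S$ is alternating or of Lie type. By (G4), $\cl(S)\le|S|^{1/3+o(1)}$, and even $\cl(S)\le|S|^{1/4+o(1)}$ unless $S=\PSL_2(q)$. Thus \eqref{eq:final} excludes $t=3$ and $t=4$. For $t=2$ it forces $S=\PSL_2(q)$ and $[S:C_S(\vartheta)]\preccurlyeq1$. Proper subgroups of $\PSL_2(q)$ have index greater than $q$ for $q>11$, so $\vartheta=\id$.

Assume that $t=1$ and $S=\Alt_n$. Then $d\le\exp(C\sqrt n)$ by \eqref{eq:final}. By \eqref{eq:classsize}, $\bar x$ moves fewer than $n/2$ points. By the prime number theorem for arithmetic progressions, there is a prime $r\ne p$ with $r\equiv3\bmod4$ and $n/2<r\le n$. Choose $r$ points containing the support of $\bar x$. The conjugates of $\bar x$ under the corresponding subgroup $\Alt_r$ form a simple subrack. This contradicts Lemma~\ref{lem:reduction} and Proposition~\ref{pro:permutations}.

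Assume that $t=1$ and that $S$ is of Lie type. Then $d\preccurlyeq q^{3\ell/2}$. By (G5), $S=\PSL_2(q)$, and each element of prime order in $\langle\bar x\rangle$ is a field automorphism of order $2$. So $\bar x$ has order $2^a$ and $\langle\bar x\rangle\cap\PGL_2(q)=1$. By Lang's theorem, $\bar x$ is conjugate in $\Aut S$ to a standard field automorphism. Thus $d\ge c_0q^{3(1-2^{-a})}$, and $a=1$.

Two cases remain:
\begin{enumerate}
\item $N=\PSL_2(Q)^2$, and $\bar x$ is the involution exchanging the factors;
\item $N=\PSL_2(Q^2)$, and $\bar x$ is a field automorphism of order $2$.
\end{enumerate}
Here $Q\to\infty$. By St\o rmer's theorem, the largest prime factor $r$ of $Q^2-1$ tends to infinity. In both cases $\bar x$ inverts an element of order $r$ in $N$. In (1), take an element of the form $(y,y^{-1})$. In (2), consider the split and the non-split maximal torus of $\PGL_2$ over $\ndF_Q$. Their groups of $\ndF_{Q^2}$-points are cyclic of order $Q^2-1$, and $\bar x$ acts on them by $y\mapsto y^Q$ and $y\mapsto y^{-Q}$. So $\bar x$ inverts cyclic groups of orders $Q+1$ and $Q-1$, whose elements of odd order lie in $N$.

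The conjugates of $\bar x$ under an inverted subgroup of order $r$ form the simple subrack $\Aff(\ndF_r,-1)$. This contradicts Lemma~\ref{lem:reduction} and Proposition~\ref{pro:affine}. Theorem~\ref{thm:main} is proved.

\begin{proof}[Proof of Corollary~\ref{cor:prime}]
By \cite[Corollary 2.5]{HMV}, the support of $V$ is an indecomposable affine rack with $\dim V$ elements. As this number is prime, the rack is simple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hopf}]
The group $G$ acts faithfully on each non-trivial conjugacy class. So, if $G$ is large enough, all these classes are simple racks with more than $C_0$ elements. Let $W$ be the infinitesimal braiding of $H$. Then $\NA(W)$ is a subalgebra of the graded Hopf algebra associated with the coradical filtration \cite{AS}.

If $W_g\ne0$ for some $g\ne1$, then $W$ has a finite-dimensional Yetter--Drinfeld submodule supported on the class of $g$. By Theorem~\ref{thm:main}, lifts of a basis of this submodule generate a subalgebra of $H$ of exponential growth. Hence $W=W_1$, that is, no two distinct group-likes of $H$ are linked by a non-trivial skew-primitive element. The link-indecomposable component $H_1$ containing $1$ is therefore connected. By Montgomery's decomposition theorem \cite{Montgomery}, $H_1$ is a Hopf subalgebra normalized by $G$, and $H=\bigoplus_{g\in G}H_1g\cong H_1\#\fie G$.
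\end{proof}

Two problems are left open by our method.

\begin{question}
For a given prime $p$, which simple racks support a finite-dimensional Nichols algebra in characteristic $p$?
\end{question}

\begin{question}
Does Theorem~\ref{thm:main} remain true for indecomposable subracks which are not simple?
\end{question}

\end{document}
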